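# Exact Bayesian Inference from Vector Approximate Message Passing with Right Rotationally Invariant Designs

Claude

*Autonomous unpublished manuscript*

**Abstract.** State evolution describes empirical averages of the iterates of vector approximate message passing (VAMP). We ask how close the algorithm comes to the posterior distribution itself. We consider Bayesian linear regression with a bounded i.i.d. prior and a right rotationally invariant design, and we assume that the fixed point reached by state evolution stays stable when Gaussian side information is added. We show that VAMP, followed by $O(\log N)$ damped steps, computes the posterior mean with expected squared error $O(\log^2N)$ summed over all $N$ coordinates. It also computes the log marginal likelihood to within $O(\log N)$. We then give a polynomial-time algorithm that samples from the posterior with inverse polynomial error in total variation and estimates the marginal likelihood with inverse polynomial relative error. Neither log-concavity nor a high-temperature condition is required.

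## 1 Introduction

We study the regression model

$$y=Ax_0+w,\qquad x_0\sim\pi^{\otimes N},\qquad w\sim N(0,I_M).\tag{1.1}$$

Put $J=A^TA$ and $h_0=A^Ty$. The posterior is $\mu_{J,h_0}$, where

$$\mu_{J,h}(dx)=\frac1{Z(J,h)}\exp\Big(h\cdot x-\tfrac12x\cdot Jx\Big)\,\pi^{\otimes N}(dx).\tag{1.2}$$

The marginal likelihood of $y$ is $Z(J,h_0)$ times an explicit Gaussian factor. For discrete or spike-and-slab priors the posterior is not log-concave, and its mean and normalizing constant are high-dimensional sums or integrals.

When $A$ is right rotationally invariant, the standard approximation is VAMP [RSF19]. Its iterates follow a scalar state evolution, and Cademartori and Rush [CR23] showed that they concentrate on it exponentially fast. Such results compare the algorithm with its own limit. Even where that limit is known to be Bayes-optimal, the conclusion is an error of $o(\sqrt N)$ in Euclidean norm and $o(N)$ in $\log Z$. This does not determine a Bayes factor, or the posterior probability of an event that depends on many coordinates.

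We prove that exact inference is possible under one scalar stability condition on state evolution.

- VAMP with a short refinement is within $O(\log N)$ of the posterior mean in Euclidean norm, and its free energy is within $O(\log N)$ of $\log Z$.
- A diffusion driven by this estimate, followed by importance resampling, samples the posterior in total variation and computes $Z$, in polynomial time.

The proof follows the posterior as further Gaussian observations turn it into a product measure. Along this path $Z$ solves a heat equation exactly. We show that the exponential of the VAMP free energy solves the same equation up to a potential of size $O(\log N)$. The two functions agree at the end of the path, and a backward induction shows that they agree up to a polynomial factor at its start.

### 1.1 Related Work

Finite sample analyses of message passing include [CR23] and, for Gaussian matrices and many more iterations, [LW22]. First-order Bayes optimality is known for Gaussian designs from [RP19, BKMMZ19]. For rotationally invariant designs, Li, Fan, Sen and Wu [LFSW22] proved it when the spectrum of $J$ is sufficiently narrow. High-temperature dynamics of the related spin glass are studied in [FMWW26]. We use none of these optimality results.

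Sampling by stochastic localization with an AMP drift is due to El Alaoui, Montanari and Sellke [EMS22]. It was applied to posteriors by Montanari and Wu [MW23] and by Cui, Yu and Liu [CYL24], with errors that are small after normalization by the dimension. Such guarantees allow the output to be nearly singular to the posterior. Montanari and Wu [MW24] sample in total variation when an auxiliary Gaussian field has a log-concave law.

For spin glasses, total variation guarantees were obtained by Huang, Montanari and Pham [HMP24] on the sphere, and by Davies, Lee, Sandhu and Shi [DLSS26] for the Sherrington–Kirkpatrick model. The latter work corrects an approximate localization process by path weights, as we do. To our knowledge, the theorems below are new even for i.i.d. Gaussian designs.

We borrow several other ideas. The free energy is the TAP, or expectation consistent, functional of [OW05]. Refining AMP by damped steps inside a region of local convexity follows [Cel24, CFLM23], which treat Gaussian matrices. Localizing to a product measure in finite time follows [BB19, EKZ22].

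### 1.2 Notation

We write $u\cdot w$ for the inner product, $\|\cdot\|$ for the Euclidean or operator norm, and $\langle B\rangle=N^{-1}\operatorname{tr}B$. The projection onto the coordinates in $S$ is $\Pi_S$. Constants $c,C>0$ do not depend on $N$, which is always taken large.

An event has *exponential probability* if its complement has probability at most $e^{-cN}$. We write $Y=O_*(\log N)$ if for every $\ell$ there is a $C$ with $\mathbb P(|Y|>C\log N)\le N^{-\ell}$.

### 1.3 Outline

Section 2 gives the algorithms and Section 3 the main results. Section 4 derives these from two random matrix estimates, and Section 5 concludes. The two estimates are proved in Sections 6 and 7, using tools collected in Section 8.

## 2 Vector AMP and a Sampler Built on It

Let $\pi_{a,\gamma}(dx)\propto e^{ax-\gamma x^2/2}\pi(dx)$, with log normalizing constant $\psi(a,\gamma)$. Primes on $\psi$ denote derivatives in $a$ and act coordinatewise. For independent $X\sim\pi$ and $G\sim N(0,1)$, set

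$$\operatorname{mmse}(\gamma)=\mathbb E\,\psi''(\gamma X+\sqrt\gamma G,\gamma).$$

Recall that $-\operatorname{mmse}'(\gamma)=\mathbb E[(\psi'')^2]$. Given a spectral law $\nu$, state evolution starts at $\gamma_0=0$ and sets

$$v_j=\operatorname{mmse}(\gamma_j),\quad \tau_j=\frac1{v_j}-\gamma_j,\quad \tilde v_j=\int\frac{\nu(d\lambda)}{\lambda+\tau_j},\quad \gamma_{j+1}=\frac1{\tilde v_j}-\tau_j=:f_\nu(\gamma_j).\tag{2.1}$$

We next define the free energy of a pair $(J,h)$. For $\theta=(a,\sqrt N\gamma)\in\mathbb R^{N+1}$, put

$$m=\psi'(a,\gamma),\qquad D_1=\operatorname{diag}\psi''(a,\gamma),\qquad v=\langle D_1\rangle .$$

Let $\tau(v)>-\lambda_{\min}(J)$ solve $\langle(J+\tau)^{-1}\rangle=v$, and put $R(v)=1/v-\tau(v)$. Jensen's inequality gives $R'\le0$. The function $\Psi(\theta)=\sum_i\psi(a_i,\gamma)$ is convex, has bounded Hessian, and has gradient

$$\mathsf m=\nabla\Psi(\theta)=\Big(m,\,-\frac{\|m\|^2+Nv}{2\sqrt N}\Big).$$

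Regarding $m$ and $v$ as functions of $\mathsf m$, define

$$\mathcal E(\mathsf m)=\tfrac12m\cdot Jm-h\cdot m+\tfrac12\log\det(J+\tau(v))+\tfrac N2\big(\log v+1-v\tau(v)\big),$$

$$\mathcal F(\theta)=\Psi(\theta)-\theta\cdot\mathsf m-\mathcal E(\mathsf m).$$

Then $\nabla\mathcal F=-\nabla^2\Psi\,\mathsf r$, where

$$\mathsf r(\theta)=\theta+\nabla\mathcal E(\mathsf m)=\Big(a+(J-R(v))m-h,\ \sqrt N(\gamma-R(v))\Big).\tag{2.2}$$

The equations $\mathsf r=0$ are the fixed point equations of VAMP. If $J$ is a multiple of the identity, they have one solution, and there $\mathcal F=\log Z(J,h)$.

> **Algorithm 1 (VAMP with refinement).** Input $(J,h,\nu)$. The integer $k$ and step size $\kappa$ are constants.
>
> 1. Set $a^0=0$. For $j=0,\dots,k$, compute
> $$b^j=\psi'(a^j,\gamma_j)/v_j-a^j,\qquad a^{j+1}=(J+\tau_j)^{-1}(h+b^j)/\tilde v_j-b^j .$$
> 2. Starting at $\theta^k=(a^k,\sqrt N\gamma_k)$, repeat $\theta\leftarrow\theta-\kappa\,\mathsf r(\theta)$ for $\lceil C\log N\rceil$ steps.
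> 3. Return $\hat m=m(\theta)$ and $\hat F=\mathcal F(\theta)$.

Suppose that $\|J\|\le\lambda_+$. Let $T_0=1+16\lambda_+^2$, $T=T_0+1$ and $\lambda_T=T_0+\lambda_++1$. Set $J_t=J+tI$ on $[0,T_0]$, and interpolate linearly to $J_T=\lambda_TI$. Then $I\preceq\dot J_t\preceq CI$. Write $\nu_t$ for the limiting spectral law of $J_t$.

> **Algorithm 2 (sampler).** Divide each of $[0,T_0]$ and $[T_0,T]$ into $N^4$ equal steps, with endpoints $t_j$. Put $B_j=J_{t_{j+1}}-J_{t_j}$.
>
> 1. Start at $H_0=h_0$. Let $\hat m_j$ be the output of Algorithm 1 on $(J_{t_j},H_j,\nu_{t_j})$, and draw $H_{j+1}\sim N(H_j+B_j\hat m_j,\,B_j)$. Call the final point $H$.
> 2. Give this path the weight
> $$W=Z(\lambda_TI,H)\exp\Big(-\sum_j\big[\hat m_j\cdot(H_{j+1}-H_j)-\tfrac12\hat m_j\cdot B_j\hat m_j\big]\Big).$$
> The first factor is a product of $N$ scalar integrals.
> 3. Generate $n$ independent paths, and select one with probability proportional to its weight.
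> 4. Return $\hat x\sim\bigotimes_i\pi_{[H]_i,\lambda_T}$ for the selected path, and the average weight $\hat Z$.

## 3 Main Result

### 3.1 Assumptions for the Main Results

**Assumption 0.** The prior $\pi$ is supported in $[-1,1]$ and is not a point mass.

**Assumption 1.** We have $J=V^T\Lambda V$, where $V$ is Haar distributed on the orthogonal group and independent of $x_0$, $w$ and the left singular vectors of $A$. The matrix $\Lambda$ is deterministic and diagonal, with entries in $[0,\lambda_+]$. Its empirical law converges to a law $\nu$ that is not a point mass.

**Assumption 2.** For each $t\in[0,T_0]$, the smallest fixed point $\gamma(t)$ of $f_{\nu_t}$ satisfies $f_{\nu_t}'(\gamma(t))<1$.

**Remark 1.** For $t\le T_0$, passing from $\nu$ to $\nu_t$ amounts to observing $x_0$ through an additional Gaussian channel of signal-to-noise ratio $t$. Assumption 2 says that this never brings state evolution to a point where its fixed point loses stability. Let $R_\nu$ be the limit of the function $R$. The fixed points solve $\gamma=t+R_\nu(\operatorname{mmse}(\gamma))$. By (3.1) below, it suffices that $\gamma\mapsto R_\nu(\operatorname{mmse}(\gamma))$ have slope less than one on $[\gamma(0),\infty)$.

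**Remark 2.** Gaussian designs are covered by conditioning on their singular values. If $M/N\to r$, then $-R_\nu'=R_\nu^2/r$. Assumption 2 therefore holds at *every* signal-to-noise ratio once $r>\sup_\gamma\gamma^2|\operatorname{mmse}'(\gamma)|$. For the uniform prior on $\{\pm1\}$ this supremum is numerically about $0.67$.

### 3.2 Main Results

**Theorem 1. [Accuracy of VAMP.]** *Under Assumptions 0–2, the constants in Algorithm 1 can be chosen so that its output on $(J,h_0,\nu)$ satisfies*

$$\mathbb E\big\|\hat m-\mathbb E[x_0\mid A,y]\big\|^2\le C\log^2N,\qquad \hat F-\log Z(J,h_0)=O_*(\log N).$$

In particular, the mean squared error of $\hat m$ per coordinate exceeds the Bayes risk by $O(\log^2N/N)$.

**Theorem 2. [Exact inference in polynomial time.]** *Under Assumptions 0–2, for every $\ell$ there is a $C$ such that Algorithm 2 with $n=\lceil N^C\rceil$ satisfies*

$$\big\|\operatorname{Law}(\hat x\mid A,y)-\mu_{J,h_0}\big\|_{\rm TV}\le N^{-\ell},\qquad \mathbb E\Big[\Big|\frac{\hat Z}{Z(J,h_0)}-1\Big|\ \Big|\ A,y\Big]\le N^{-\ell},$$

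*with probability at least $1-N^{-\ell}$ over $(A,y)$.*

**Remark 3.** Running time is counted in real arithmetic. Scalar operations have unit cost; these include evaluating $\psi$, its derivatives, $\tau(v)$ and (2.1), and sampling from $\pi_{a,\gamma}$. The exponent $C$ depends on $\pi,\nu,\lambda_+$ and $\ell$, and we make no attempt to optimize it.

### 3.3 State Evolution

The derivatives of the maps $\gamma_j\mapsto\tau_j$ and $\tau_j\mapsto\gamma_{j+1}$ are the squared coefficients of variation of $\psi''$ and of $(\lambda+\tau_j)^{-1}$. So for $t<T$ both sequences increase strictly. They converge to $\gamma=\gamma(t)$ and $\tau\ge1$, with $1/v=\gamma+\tau$. At this fixed point put

$$s_1=-\operatorname{mmse}'(\gamma),\qquad s_2=\int\frac{\nu_t(d\lambda)}{(\lambda+\tau)^2},\qquad \rho=\frac1{v^2}-\frac1{s_2}=-R'_{\nu_t}(v).$$

Then $f'_{\nu_t}(\gamma)=(s_1/v^2-1)(s_2/v^2-1)$, so stability is equivalent to

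$$\rho s_1<1.\tag{3.1}$$

For $t\ge T_0$, condition (3.1) is automatic. Indeed, $\nu_t$ is supported in some $[l,l+\lambda_+]$ with $l\ge T_0$. Hence $s_2-v^2\le\lambda_+^2(l+\tau)^{-4}$ and $v\ge\frac12(l+\tau)^{-1}$, so $\rho\le16\lambda_+^2$, while $s_1\le v\le1/T_0$.

A stable smallest fixed point depends continuously on $t$. By Dini's theorem, $\gamma_j\to\gamma(t)$ uniformly on $[0,T]$.

Let $B_t$ be an independent Brownian motion, and define the observation process

$$dh_t=\dot J_tx_0\,dt+\dot J_t^{1/2}dB_t.\tag{3.2}$$

For each $t$ we can write $h_t=J_tx_0+V^T\Lambda_t^{1/2}\xi$, where $J_t=V^T\Lambda_tV$ and $\xi$ is standard Gaussian and independent of $(V,x_0)$. For Algorithm 1 on $(J_t,h_t,\nu_t)$, set $p^j=a^j-\gamma_jx_0$ and $q^j=b^j-\tau_jx_0$. Then

$$q^j=\frac{\psi'(a^j,\gamma_j)-x_0}{v_j}-p^j,\qquad Vp^{j+1}=\frac{(\Lambda_t+\tau_j)^{-1}(\Lambda_t^{1/2}\xi+Vq^j)}{\tilde v_j}-Vq^j.\tag{3.3}$$

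**Lemma 1.** *Fix $t$ and $k$. The empirical laws of the rows of $(x_0,p^1,\dots,p^k)$ and of $(\operatorname{diag}\Lambda_t,\xi,Vq^0,\dots,Vq^k)$ converge in Wasserstein-2 distance to those of $(X,P_1,\dots,P_k)$ and $(\lambda,\xi,Q_0,\dots,Q_k)$. Here $P$ and $Q$ are centered Gaussian vectors, independent of $X$ and of $(\lambda,\xi)$ respectively, with*

$$\mathbb EP_iP_j=\gamma_{\min(i,j)},\qquad \mathbb EQ_iQ_j=\tau_{\min(i,j)}.$$

*Each fixed tolerance is met with exponential probability.*

*Proof.* The maps in (3.3) are Lipschitz and have mean derivative zero in their Gaussian arguments. The joint Gaussian limit is therefore the general state evolution theorem of [RSF19]. In it, the covariances of $Q$ and $P$ are the limiting inner products of the two right sides of (3.3).

The stated covariances follow by induction, as in [Tak22]. If $P$ has them, then $\gamma_jX+P_j$ is sufficient for all earlier observations. For $i\le j$, the two posterior mean errors thus have covariance $v_j$, and Stein's lemma gives $\mathbb EQ_iQ_j=1/v_i-\gamma_i=\tau_i$. The second identity in (3.3) then gives $\mathbb EP_{i+1}P_{j+1}=1/\tilde v_i-\tau_i=\gamma_{i+1}$.

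Finally, on $\|\xi\|\le2\sqrt N$ the iterates are Lipschitz in $(x_0,\xi,\sqrt NV)$. Concentration for product measures, Gaussian measure and Haar measure upgrades convergence in probability to exponential probability. ∎

Stein's lemma also gives $p^i\cdot q^j/N\to0$ for all $i,j\le k$.

## 4 A General Comparison Result

### 4.1 Conditions

A ball in $\mathbb R^{N+1}$ is *$c$-stable* for $J$ if the following two conditions hold for all $\theta,\theta'$ in it.

**Condition 1.** We have $v\ge c$, $\tau(v)\ge c$ and $-R'(v)\langle D_1^2\rangle\le1-c$.

**Condition 2.** With $\mathsf u=\nabla\Psi(\theta)-\nabla\Psi(\theta')$,

$$\mathsf u\cdot(\mathsf r(\theta)-\mathsf r(\theta'))\ge c\,\mathsf u\cdot(\theta-\theta').$$

Neither condition involves $h$. Convexity and smoothness of $\Psi$ give $\|\mathsf u\|^2\le C\,\mathsf u\cdot(\theta-\theta')$. So stability persists, with $c/2$ in place of $c$, when $J$ changes slightly in operator norm.

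Call $(t,h)$ *regular* if, for the input $(J_t,h,\nu_t)$, the ball of radius $\epsilon\sqrt N$ about $\theta^k$ is $c$-stable and $\|\mathsf r(\theta^k)\|\le\eta\sqrt N$. Let $\mathcal O$ be the relative interior of the set of regular pairs in $[0,T]\times\mathbb R^N$. This set depends on $A$.

**Lemma 2.** *Given $c$ and $\epsilon$, let $\eta$ and $\kappa$ be small. At a regular pair, $\mathsf r$ has a unique zero $\theta(t,h)$ in the ball. Algorithm 1 approximates this zero to within $N^{-2}$. On $\mathcal O$ the zero is smooth in $h$ and piecewise $C^1$ in $t$, with $\|\nabla_h\theta\|\le C$ and $\|\partial_t\theta\|\le C\sqrt N$. Moreover, throughout the ball,*

$$\mathbf H(\theta):=D_1^{-1}+J_t-R(v)\succeq cI.$$

*Proof.* Put $\Delta=\theta-\theta'$ and $\mathsf r_\Delta=\mathsf r(\theta)-\mathsf r(\theta')$. By (2.2) and Condition 1, $\|\mathsf r_\Delta-\Delta\|\le C\|\mathsf u\|$. Condition 2 gives $\|\mathsf u\|\le C\|\mathsf r_\Delta\|$. Hence $\|\Delta\|\le C\|\mathsf r_\Delta\|$.

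So $\mathsf r$ is bi-Lipschitz, and its image contains the ball of radius $\epsilon\sqrt N/C$ about $\mathsf r(\theta^k)$. This gives a unique zero $\theta^*$, within $C\eta\sqrt N$ of $\theta^k$. The implicit function theorem gives the stated regularity.

Now take $\theta'=\theta^*$ and define

$$\mathcal L(\theta)=\Psi(\theta)-\Psi(\theta^*)-\nabla\Psi(\theta^*)\cdot\Delta+\tfrac{c_1}2\|\Delta\|^2.$$

This function is comparable to $\|\Delta\|^2$ and has bounded Hessian. For small $c_1$,

$$\nabla\mathcal L\cdot\mathsf r\ge c\,\mathsf u\cdot\Delta+c_1\big(\|\Delta\|^2-C\|\mathsf u\|\|\Delta\|\big)\ge\tfrac{c_1}2\|\Delta\|^2.$$

Each damped step therefore shrinks $\mathcal L$ by a fixed factor, and the iterates stay in the ball.

For the last claim, apply Condition 2 infinitesimally in a direction $(w,0)$ and use $R'\le0$. With $u=D_1w$, this gives $u\cdot\mathbf Hu\ge c\,w\cdot D_1w\ge c\|u\|^2$. ∎

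**Lemma 3.** *There are $c,\epsilon>0$ such that for each $\eta>0$ there are $k$ and $\epsilon_0>0$ with the following property. With exponential probability, $\mathcal O$ contains the tube*

$$\{(t,h):0\le t\le T,\ \|h-h_t\|\le\epsilon_0\sqrt N\}.$$

We fix these constants, with $\eta$ as in Lemma 2. Quantities evaluated along $h_t$ may be defined arbitrarily off the event in Lemma 3.

### 4.2 An Approximate Heat Equation

On $\mathcal O$, let $F(t,h)$ and $m(t,h)$ be the values of $\mathcal F$ and $m$ at $\theta(t,h)$, and put $D_2=(J_t+\tau(v))^{-1}$. Since $\mathcal F$ is stationary at this point,

$$\nabla_hF=m,\qquad \partial_tF=-\tfrac12m\cdot\dot J_tm-\tfrac12\operatorname{tr}(\dot J_tD_2).$$

Consequently

$$\partial_tF+\tfrac12m\cdot\dot J_tm+\tfrac12\operatorname{tr}(\dot J_t\nabla_hm)=\delta,\qquad \delta(t,h):=\tfrac12\operatorname{tr}\dot J_t(\nabla_hm-D_2).\tag{4.1}$$

The function $\log Z(J_t,h)$ satisfies the same equation with $\delta=0$. It equals $F$ at $t=T$.

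**Lemma 4.** *Uniformly in $t$,*

$$\mathbb E\big[e^{T|\delta(t,h_t)|}1_{\{(t,h_t)\in\mathcal O\}}\big]\le N^C.$$

### 4.3 Comparison with the Posterior

Let $\mathcal H_t$ be generated by $A$ and $(h_s)_{s\le t}$. Given $\mathcal H_t$, the law of $x_0$ is $\mu_{J_t,h_t}$; denote its mean by $\bar m_t$. By the innovations theorem,

$$dh_t=\dot J_t\bar m_t\,dt+\dot J_t^{1/2}d\bar B_t,$$

where $\bar B$ is an $\mathcal H_t$-Brownian motion. Write $m_t=m(t,h_t)$, $\delta_t=\delta(t,h_t)$ and $\Delta_t=\log Z(J_t,h_t)-F(t,h_t)$.

**Lemma 5.** *Each of $\Delta_0$, $\int_0^T\delta_t\,dt$ and $\int_0^T\|m_t-\bar m_t\|^2dt$ is $O_*(\log N)$.*

*Proof.* Fix $s$, and let $\mathcal A$ be the event that a path stays in $\mathcal O$ during $[s,T]$. Lemma 4 and Jensen's inequality give

$$\mathbb E\Big[1_{\mathcal A}\exp\Big|\int_s^T\delta_t\,dt\Big|\Big]\le N^C.\tag{4.2}$$

This proves the claim about $\int\delta_t\,dt$.

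Let $\mathbb P_s$ be the law of $(h_t)_{t\ge s}$ given $\mathcal H_s$. Let $\mathbb Q_s$ be the law of the process started at $h_s$ and given by

$$dh'_t=\dot J_t\,m(t,h'_t)\,dt+\dot J_t^{1/2}d\bar B_t,$$

with the drift set to zero after the first exit from $\mathcal O$.

Relative to the driftless process, $\mathbb P_s$ has density $Z(J_T,h_T)/Z(J_s,h_s)$. By Girsanov's theorem, Itô's formula and (4.1), the density of $\mathbb Q_s$ on $\mathcal A$ is $\exp\big(F(T,h_T)-F(s,h_s)-\int_s^T\delta_t\,dt\big)$. The terminal values cancel, so

$$\log\frac{d\mathbb P_s}{d\mathbb Q_s}=-\Delta_s+\int_s^T\delta_t\,dt\qquad\text{on }\mathcal A.\tag{4.3}$$

We prove by backward induction on $s$ that

$$\int_s^T\|m_t-\bar m_t\|^2dt=O_*(\log N).\tag{4.4}$$

This is trivial for $s=T$. Suppose it holds for $s'$, and let $0\le s'-s\le\sigma$.

The map $m(t,\cdot)$ is Lipschitz on the tube, and $h$ and $h'$ have the same driving noise. By Gronwall's inequality, as long as $h'$ remains in the tube,

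$$\|h'_t-h_t\|\le C_1\int_s^T\|m_u-\bar m_u\|\,du\le2C_1\sigma\sqrt N+O_*(\log N).$$

Here we used the trivial bound $\|m_u-\bar m_u\|\le2\sqrt N$ on $[s,s']$. Choose $\sigma=\epsilon_0/(4C_1)$. Then $h'$ stays in the tube, except with probability smaller than every power of $N$. With such an exception, therefore, $\mathbb Q_s(\mathcal A)\ge1/2$.

By (4.3),

$$\mathbb Q_s(\mathcal A)=e^{\Delta_s}\,\mathbb E\big[1_{\mathcal A}e^{-\int_s^T\delta_t\,dt}\mid\mathcal H_s\big].$$

So (4.2) and Markov's inequality give $\Delta_s\ge-O_*(\log N)$. In the other direction, $d\mathbb Q_s/d\mathbb P_s$ exceeds $N^\ell$ with probability at most $N^{-\ell}$. Thus $\Delta_s=O_*(\log N)$, and (4.3) is $O_*(\log N)$ as well.

On $\mathcal A$, Girsanov's formula also expresses (4.3) as $Y+\frac12Y^\circ$. Here $Y$ is the terminal value of a martingale with quadratic variation

$$Y^\circ=\int_s^T(\bar m_t-m_t)\cdot\dot J_t(\bar m_t-m_t)\,dt.$$

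Since $\mathbb E\,e^{-Y/2-Y^\circ/8}\le1$, we have $Y\ge-Y^\circ/4-O_*(\log N)$. Hence $Y^\circ=O_*(\log N)$, which gives (4.4) for $s$. The step $\sigma$ is a fixed constant, so finitely many steps reach $s=0$. ∎

### 4.4 Theorem 1 Proof

The statement about $\hat F$ follows from Lemmas 2 and 5. For the mean, it suffices to bound $\varepsilon_t=\bar m_t-m_t$ at $t=0$.

Let $\chi(t,h)$ be the minimum of $1$ and the distance from $h$ to the complement of $\{h':(t,h')\in\mathcal O\}$. Extended by zero, $\chi\delta$ is Lipschitz in $h$. On $\mathcal O$, the derivatives of $m$ used below are bounded by powers of $N$. By Lemma 3, stopping the path when $\chi<1$, or replacing $\delta$ by $\chi\delta$, therefore causes exponentially small errors in $L^2$.

For $t\le1$ we have $\dot J_t=I$. Differentiating (4.1) in $h$ and applying Itô's formula shows that $m_t$ has drift $(\nabla_hm)\varepsilon_t+\nabla_h\delta$. Since $\bar m_t$ is a martingale, up to the errors just described,

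$$\varepsilon_0=\mathbb E[\varepsilon_t\mid\mathcal H_0]+\int_0^t\mathbb E\big[(\nabla_hm)\varepsilon_s+\nabla_h(\chi\delta)(s,h_s)\mid\mathcal H_0\big]\,ds.\tag{4.5}$$

Write $h_s=h_0+sx_0+\sqrt s\,g$, with $g$ standard Gaussian and independent of $(A,x_0,h_0)$. Gaussian integration by parts, Bessel's inequality and Lemma 4 give

$$\mathbb E\big\|\mathbb E[\nabla_h(\chi\delta)\mid\mathcal H_0]\big\|^2=\frac1s\,\mathbb E\big\|\mathbb E[\chi\delta\,g\mid\mathcal H_0]\big\|^2\le\frac1s\,\mathbb E(\chi\delta)^2\le\frac{C\log^2N}s.$$

Lemma 5 and the bound $\|\varepsilon_t\|\le2\sqrt N$ give $\mathbb E\int_0^1\|\varepsilon_t\|^2dt\le C\log N$. Average (4.5) over $t\in[0,1]$ and take $L^2$ norms. Since $s^{-1/2}$ is integrable, $\mathbb E\|\varepsilon_0\|^2\le C\log^2N$. ∎

### 4.5 Theorem 2 Proof

Given $(A,y)$, let $P^\circ$ be the law of the true path $(h_{t_j})_j$, and let $Q^\circ$ be the law of one path of Algorithm 2. Comparing both with independent $N(0,B_j)$ increments gives the exact identity

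$$\frac{dP^\circ}{dQ^\circ}=\frac W{Z(J,h_0)}=:\omega .$$

We bound $\omega$ along the true path. With exponential probability, $\|h_t-h_{t_j}\|\le1/N$ for all $j$ and all $t\in[t_j,t_{j+1}]$. Lemmas 2 and 3 then give $\|m_t-\hat m_j\|\le C/N$.

Now $\log\omega$ is obtained from $\log(d\mathbb P_0/d\mathbb Q_0)$ by replacing $m_t$ with $\hat m_j$ in the Girsanov exponent of $\mathbb Q_0$. The difference consists of a drift of size $O(N^{-1/2})$ and a martingale with quadratic variation $O(N^{-2})$. By (4.3) and Lemma 5, $\log\omega=O_*(\log N)$.

By Markov's inequality, there is thus a $C'$ such that $P^\circ(\omega>N^{C'})\le N^{-\ell}/4$, with probability at least $1-N^{-\ell}$ over $(A,y)$. Let $\bar\omega$ be the average of the $n$ proposal weights $\omega_i$. Splitting each weight at $N^{C'}$, as in [CD18], gives

$$\mathbb E|\bar\omega-1|\le\sqrt{N^{C'}/n}+N^{-\ell}/2\le N^{-\ell}$$

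for $n\ge4N^{C'+2\ell}$. This proves the claim for $\hat Z$.

For any path functional $0\le f\le1$, the ratio $\sum_i\omega_if_i/\sum_i\omega_i$ differs from $n^{-1}\sum_i\omega_if_i$ by at most $|\bar\omega-1|$. The latter average has expectation $\int f\,dP^\circ$. So the selected path is within $N^{-\ell}$ of $P^\circ$ in total variation. Under $P^\circ$, step 4 draws from the conditional law of $x_0$ given the path, and its output has law exactly $\mu_{J,h_0}$. ∎

### 4.6 Proof Discussion

State evolution enters only at a fixed number of iterations, through Lemma 3. It is never needed at the precision of Theorem 1. That precision comes from Lemma 4, where the two traces in $\delta$, each of order $N$, cancel to within the number of matrix-vector products used by Algorithm 1. The cancellation relies on tuning $\gamma$ to the empirical variance $v$, which is the role of the refinement.

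The backward induction is what makes an a priori proof of Bayes optimality unnecessary. The tube has width of order $\sqrt N$, so it tolerates a completely wrong drift for a short but fixed time.

## 5 Conclusion and Future Work

When the VAMP fixed point is stable under side information, the posterior of a rotationally invariant linear model can be sampled and normalized in polynomial time. We have not treated unbounded priors or generalized linear models, and we prove no converse when Assumption 2 fails. It would also be useful to replace the $O(\log N)$ bound on the log weights by $O(1)$, which would allow a bounded number of proposals for a fixed accuracy.

## 6 Proof of Lemma 3

Fix $t<T$ and drop it from the notation. The scalars $\gamma,\tau,v,s_1,s_2,\rho$ are those of Section 3.3, and $\rho>0$. We evaluate $m$, $D_1$ and $\mathsf K=\nabla^2\Psi$ at $\theta^k$, and put $D_2=(J+\tau)^{-1}$.

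We introduce a small $\eta'>0$ and consider all coordinate sets $S$ with $|S|\le\eta'N$. The symbol $o(1)$ denotes an error that can be made arbitrarily small by taking $\eta'$ small, then $k$ large, then $N$ large. Such errors are uniform in $S$ and in the vectors below, and the bounds hold with exponential probability.

By Lemma 1, $\|a^{k+1}-a^k\|=o(1)\sqrt N$. The VAMP update then gives $\|\mathsf r(\theta^k)\|=o(1)\sqrt N$. Condition 1 holds on a small ball by Lemma 1 and (3.1). The main task is Condition 2.

### 6.1 Reduction to a Matrix Inequality

Put $\mathsf K_S=\mathsf K+\eta'I+\Pi_S$. We will show that, for some $c_0>0$ and all $\mathsf u\in\mathbb R^{N+1}$,

$$\mathcal Q(\mathsf u):=\mathsf u\cdot\mathsf K_S^{-1}\mathsf u+\mathsf u\cdot\nabla^2\mathcal E\,\mathsf u\ge c_0\|\mathsf u\|^2.\tag{6.1}$$

To see that this suffices, take $\theta,\theta'$ within $\epsilon\sqrt N$ of $\theta^k$. Let $S$ contain the coordinates at which either differs from $\theta^k$ by more than $\sqrt\epsilon$. All cumulants of $\pi_{a,\gamma}$ are bounded and Lipschitz in $(a,\gamma)$. So for small $\epsilon$, the average of $\nabla^2\Psi$ over $[\theta,\theta']$ is at most $\mathsf K_S$.

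The vector $\mathsf u$ of Condition 2 therefore satisfies $\mathsf u\cdot(\theta-\theta')\ge\mathsf u\cdot\mathsf K_S^{-1}\mathsf u$. Also, $\nabla^2\mathcal E$ is bounded and varies by $O(\epsilon)$ in operator norm. Hence $\mathsf u\cdot(\mathsf r(\theta)-\mathsf r(\theta'))$ is at least $c_0\|\mathsf u\|^2/2$, and also at least $\mathsf u\cdot(\theta-\theta')-C\|\mathsf u\|^2$. A convex combination of these two bounds gives Condition 2.

Write $\mathsf u=(u,u_0)$ and $z=-2u_0-2m\cdot u/\sqrt N$. Then $\|\mathsf u\|^2$ is comparable to $\|u\|^2+z^2$, and differentiating $\mathcal E$ gives

$$\mathsf u\cdot\nabla^2\mathcal E\,\mathsf u=u\cdot D_2^{-1}u-\frac{\|u\|^2}v-\frac\rho2z^2+o(1)\|\mathsf u\|^2.\tag{6.2}$$

Define

$$e_1=x_0-m,\qquad e_2=a^k/\gamma_k-m,\qquad e_3=\psi'''(a^k,\gamma_k)-D_1e_2 .$$

Let $L=\operatorname{span}(e_1,e_2)=\operatorname{span}(p^k,q^k)$. After division by $N$, and up to $o(1)$, the Gram matrices of $(e_1,e_2)$ for the standard and the $D_2$-weighted inner products are

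$$\operatorname{diag}\Big(v,\frac{\tau v}\gamma\Big)\quad\text{and}\quad\operatorname{diag}(s_2,s_3),\qquad s_3=\frac{\tau(v-\tau s_2)}{\gamma^2}>0.\tag{6.3}$$

Indeed, by (3.3) the rows of $Ve_1$ and $\gamma Ve_2$ have limiting forms $E=-(\sqrt\lambda\,\xi+Q)/(\lambda+\tau)$ and $-\tau E-Q$, with $Q\sim N(0,\tau)$. Given $\lambda$, these are uncorrelated, with variances $1/(\lambda+\tau)$ and $\tau\lambda/(\lambda+\tau)$.

Since $m$ is the scalar posterior mean, we also have $e_1\cdot D_1e_1/N=s_1+o(1)$ and $e_1\cdot e_3/N=o(1)$.

### 6.2 Directions Orthogonal to $L$

Let $\hat v\ge v$ be close to $v$. Choose small $\omega_1,\omega_2\ge0$ such that

$$\mathbb E\,(1/\psi''-\omega_1)^{-1}=\int(\lambda+\tau-\omega_2)^{-1}\nu_t(d\lambda)=\hat v .$$

Then $\omega_i=(\hat v-v)/s_i+O((\hat v-v)^2)$. Hence

$$\zeta:=\omega_1+\omega_2+\frac1{\hat v}-\frac1v=(\hat v-v)\Big(\frac1{s_1}-\rho\Big)+O((\hat v-v)^2).\tag{6.4}$$

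By (3.1), $\zeta>0$ when $\hat v$ is slightly larger than $v$. Put

$$D_S=D_1+2\eta'I+2\Pi_S,\qquad \hat D_1=(D_S^{-1}-\omega_1)^{-1},\qquad \hat D_2=(D_2^{-1}-\omega_2)^{-1}.$$

**Lemma 6.** *For every $S$ and every $u'\perp L$ there are vectors $w_1,w_2$ such that*

$$\sum_{i=1}^2\big(2w_i\cdot u'-w_i\cdot\hat D_iw_i\big)\ge\Big(\frac1{\hat v}-o(1)\Big)\|u'\|^2 .$$

*The inner products of $w_1$ with $e_1,e_2,D_1e_1,e_3$, and of $w_2$ with $e_1,e_2,D_2e_1,D_2e_2$, are $o(1)\sqrt N\|u'\|$.*

*Proof.* Let $U$ be the span of $p^1,\dots,p^k,q^0,\dots,q^k$. By Lemma 1, the normalized Gram matrix of these vectors has a nonsingular limit, in which the two families are orthogonal. Decompose $u'=g_1+g_2+u^\perp$, with $g_1\in\operatorname{span}(p^j)$, $g_2\in\operatorname{span}(q^j)$ and $u^\perp\perp U$.

Since $u'\perp L$, the entries of $g_1$ are asymptotically centered Gaussian and independent of $(X,P_k)$. Likewise, those of $Vg_2$ are asymptotically centered Gaussian and independent of $(\lambda,\xi,Q_k)$. After normalization, these convergences are uniform over the two finite-dimensional spans. So the $g_i$ have the stated small inner products, and

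$$g_i\cdot\hat D_ig_i=\hat v\|g_i\|^2+o(1)\|u'\|^2 .$$

Here Gaussian tails make the contribution of $S$ negligible, uniformly in $k$.

Next define

$$W_1=\big(U+\hat D_1U+\operatorname{span}(D_1e_1,e_3)\big)^\perp,\qquad W_2=(U+\hat D_2U+D_2U)^\perp .$$

Let $A_i$ be the operator on $U^\perp$ with quadratic form

$$u\cdot A_iu=\max_{w\in W_i}\big(2w\cdot u-w\cdot\hat D_iw\big).$$

It is the inverse of the compression of $\hat D_i$ to $W_i$, extended by zero on a space of dimension $O(k)$. For fixed $\eta_0>0$, the normalized trace of $(A_i+\eta_0)^{-1}$ is therefore at most $\hat v+o(1)$.

Condition on $x_0$, $\xi$ and the products that determine $V$ on $U$. Then $A_1$ and $VA_2V^T$ are fixed, and $V$ is Haar on $U^\perp$ by Lemma 8. Applying Lemma 9 to the operators $A_i+\eta_0$ gives $A_1+A_2\succeq(1/\hat v-4\eta_0)I$. The failure probability is $e^{-cN}$, with $c$ independent of $k$ and $\eta'$. For small $\eta'$ we can take a union bound over $S$.

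Let $w_i^\perp\in W_i$ attain the maximum for $u^\perp$, and set $w_i=g_i/\hat v+w_i^\perp$. The cross terms vanish by the definition of $W_i$. The left side in the lemma is thus

$$\frac{\|g_1\|^2+\|g_2\|^2}{\hat v}+u^\perp\cdot(A_1+A_2)u^\perp+o(1)\|u'\|^2.$$

Since $\eta_0$ is arbitrary, this proves the lemma. ∎

### 6.3 Two Lower Bounds

Write $u=u_L+u'$ with $u_L\in L$ and $u'\perp L$, and put $\alpha_i=e_i\cdot u/\sqrt N$. We repeatedly use $u\cdot B^{-1}u\ge2w\cdot u-w\cdot Bw$ for $B\succ0$.

First take $\hat v>v$. We have $\mathsf u\cdot\mathsf K_S^{-1}\mathsf u\ge u\cdot D_S^{-1}u$, so (6.2), (6.4) and Lemma 6 give

$$\mathcal Q\ge\zeta\|u\|^2-C(\alpha_1^2+\alpha_2^2+z^2)-o(1)\|\mathsf u\|^2.\tag{6.5}$$

For the second bound, apply Lemma 6 with $\hat v=v$. Consider test vectors of the form

$$\mathsf w=\big(w-\beta(2m+e_2)/\sqrt N,\ -2\beta\big).$$

They satisfy $\mathsf w\cdot\mathsf u=w\cdot u+\beta(z-\alpha_2)$. Moreover, $\mathsf w\cdot\mathsf K\mathsf w$ is the variance, under $\bigotimes_i\pi_{a_i^k,\gamma_k}$, of

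$$w\cdot x+\frac\beta{\sqrt N}\sum_i\Big[(x_i-m_i)^2-[e_2]_i(x_i-m_i)\Big].$$

Thus $\mathsf w\cdot\mathsf K\mathsf w=w\cdot D_1w+2\beta\,w\cdot e_3/\sqrt N+\beta^2(s_0+o(1))$, where, in the scalar channel,

$$s_0=\mathbb E\big[\psi''''+2(\psi'')^2-2e_2\psi'''+e_2^2\psi''\big].$$

Stein's lemma gives $\mathbb E[e_2f(a)]=\mathbb Ef'(a)$ in that channel. Hence $\mathbb E[e_2\psi''']=\mathbb E\psi''''$ and $\mathbb E[e_2^2\psi'']=v/\gamma-s_1+\mathbb E\psi''''$. The fourth cumulant cancels, and

$$s_0=s_1+v/\gamma .$$

For $\mathsf K_S$ we use the test vector with $w=w_1+\alpha_1e_1/(s_1\sqrt N)$ and $\beta=(z-\alpha_2)/s_0$. The part $\eta'I+\Pi_S$ of $\mathsf K_S$ contributes at most

$$2\eta'\|w_1\|^2+2\|\Pi_Sw_1\|^2+o(1)\|\mathsf u\|^2,$$

because $m,e_1,e_2$ have uniformly integrable squared entries. The first two terms are included in $w_1\cdot D_Sw_1$. For $D_2$ we use the test vector $w_2+(\alpha_1e_1/s_2+\alpha_2e_2/s_3)/\sqrt N$.

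By Lemma 6, the terms in $w_1,w_2$ pay for $\|u'\|^2/v$ in (6.2). By (6.3), what remains is

$$\mathcal Q\ge\Big(\frac1{s_1}+\frac1{s_2}-\frac1{v^2}\Big)\alpha_1^2+\frac{(z-\alpha_2)^2}{s_0}+\Big(\frac1{s_3}-\frac\gamma{\tau v^2}\Big)\alpha_2^2-\frac\rho2z^2-o(1)\|\mathsf u\|^2.\tag{6.6}$$

The coefficient of $\alpha_1^2$ is $1/s_1-\rho>0$. Using $1/v=\gamma+\tau$, the coefficient of the third term equals

$$\frac{\gamma(s_2-v^2)}{v^2(v-\tau s_2)}=\frac1{1/\rho-v/\gamma}>0.$$

By Cauchy–Schwarz, the second and third terms together are at least $z^2/(s_1+1/\rho)$. This exceeds $\rho z^2/2$ precisely because $\rho s_1<1$. So the form in (6.6) is positive definite in $(\alpha_1,\alpha_2,z)$. Adding a small multiple of (6.5) to (6.6) proves (6.1).

### 6.4 Uniformity Along the Path

We have shown that each $t<T$ has constants $c_t,\epsilon_t$ such that, for every large $k$, the ball of radius $\epsilon_t\sqrt N$ about $\theta^k(t,h_t)$ is $c_t$-stable with exponential probability. The same holds at $t=T$, where $\mathcal E$ is linear and $a^1=h_T$.

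By Lemma 1, for $k'>k$ the limit of $\|\theta^{k'}-\theta^k\|^2/N$ is at most $C(\gamma(t)-\gamma_k)$. This tends to zero uniformly in $t$. For fixed $k$, the vector $\theta^k/\sqrt N$ is uniformly continuous in $(t,h/\sqrt N)$ on bounded sets. Also, for each fixed $\sigma>0$, with exponential probability,

$$\sup_{|t-s|\le\sigma}\|h_t-h_s\|\le C\sqrt{\sigma N}.$$

The constants $c_t/2$ and $\epsilon_t/2$ therefore work at every time in a neighborhood of $t$, for all $k$ beyond a common threshold. A finite subcover gives constants that work at each fixed time.

Now fix $k$ so large that the residual is at most $\eta\sqrt N/2$, again with exponential probability at each fixed time. Take a union bound over a fine finite grid of times, and halve $c$ and $\epsilon$. The same continuity bounds then cover all pairs in a sufficiently thin tube. ∎

## 7 Proof of Lemma 4

We first treat a diagonal matrix that is independent of the eigenvectors. Given $c'>0$, let $\varphi$ be a smooth function that vanishes on $(-\infty,0]$ and equals $1/x$ on $[c',\infty)$. The Fourier transform of $\varphi'$ is integrable. By Duhamel's formula, $\varphi$ is then Lipschitz on symmetric matrices in both the trace norm and the Hilbert–Schmidt norm.

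**Lemma 7.** *Let $D_1$ be a deterministic diagonal matrix with diagonal entries in $(0,1]$, satisfying Condition 1 for $J_t$. Put $\mathbf H=D_1^{-1}+J_t-R(v)$. If $c'$ is small enough, then*

$$Y=\operatorname{tr}\dot J_t\big(\varphi(\mathbf H)-D_2\big)$$

*satisfies $\mathbb Ee^{T|Y|}\le C$, uniformly in $D_1$ and $t$.*

*Proof.* As a function of $V$, the variable $Y$ is $C\sqrt N$-Lipschitz in Hilbert–Schmidt norm. By Lemma 8 it is sub-Gaussian about its mean, with constant variance proxy. It remains to show that $\mathbb EY=O(1)$.

Put $A_i=D_i^{-1}$, so that $\mathbf H=A_1+A_2-1/v$ and $\langle D_1\rangle=\langle D_2\rangle=v$. Shift the $A_i$ as in (6.4), now using empirical averages. Lemma 9 then gives $\mathbf H\succeq2c'I$ with exponential probability.

In all expectations below we insert a Lipschitz cutoff in $\lambda_{\min}(\mathbf H)$ between $c'$ and $2c'$. The cutoff and its derivatives cause exponentially small errors. On its support, $\Sigma=\mathbf H^{-1}$ is bounded. So is $\Sigma A_2$, and hence so is $\Sigma A_1$. Put $g=\mathbb E\langle\Sigma\rangle$.

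*A first approximation.* Let $X_i=D_i/v-I$ and $\kappa_i^2=\langle X_i^2\rangle$. These matrices have trace zero, and Condition 1 keeps $\kappa_1\kappa_2$ bounded below one. The matrix

$$\Sigma_n=v(I+X_1)\sum_{j<n}(X_2X_1)^j(I+X_2)$$

satisfies $\mathbf H\Sigma_n=I-(I+X_2)^{-1}(X_2X_1)^n(I+X_2)$.

By asymptotic freeness [CS06], the normalized Hilbert–Schmidt norm of $(X_2X_1)^n$ is $(\kappa_1\kappa_2)^n+o(1)$. Freeness also gives $\langle B\Sigma_n\rangle=\langle BD_2\rangle+o(1)$ for $B=I$ and $B=A_2$. Letting $n$ grow, we obtain

$$g=v+o(1),\qquad \mathbb E\langle\Sigma A_2\rangle=1+o(1).$$

Define $\omega_1=\mathbb E\langle\Sigma A_2\rangle/g-1/v$ and $\omega_2=\mathbb E\langle\Sigma A_1\rangle/g-1/v$. Then

$$\omega_1+\omega_2=1/g-1/v,\qquad \omega_1,\omega_2=o(1).\tag{7.1}$$

*Improving the error.* We use the invariance argument of [PV00]. Replace $V$ by $Ve^{sX}$, where $X=E_{ab}-E_{ba}$ is a difference of matrix units. The derivative of $\Sigma$ at $s=0$ is $-\Sigma(A_2X-XA_2)\Sigma$, and it has mean zero. Multiply on the left by a bounded deterministic matrix $B$, take the $(a,b)$ entry, and sum over $a,b$. This gives

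$$\mathbb E\big[\langle B\Sigma A_2\rangle\langle\Sigma\rangle-\langle B\Sigma\rangle\langle\Sigma A_2\rangle\big]=O(1/N).$$

The remaining terms are single traces of bounded matrices, divided by $N^2$.

By concentration, $\langle\Sigma\rangle$ and $\langle\Sigma A_2\rangle$ have standard deviation $O(1/N)$, so the expectations factor. Combining this with $\Sigma\mathbf H=I$ gives $\mathbb E\langle B\Sigma(A_1+\omega_1)\rangle=\langle B\rangle+O(1/N)$. Replace $B$ by $(A_1+\omega_1)^{-1}B$, and repeat the argument in the eigenbasis of $J_t$. We get

$$\mathbb E\langle B\Sigma\rangle=\langle B(A_i+\omega_i)^{-1}\rangle+O(1/N).\tag{7.2}$$

This holds for bounded deterministic $B$ when $i=1$, and for bounded $B$ with $VBV^T$ deterministic when $i=2$.

Take $B=I$ in (7.2). Then

$$1/g=1/v+(1+\kappa_i^2)\omega_i+O(\omega_i^2+1/N).$$

By (7.1), $\omega_2=\kappa_1^2\omega_1$ and $\omega_1=\kappa_2^2\omega_2$, up to errors $O(\omega_1^2+\omega_2^2+1/N)$. Since $\kappa_1\kappa_2$ is bounded below one and $\omega_i=o(1)$, this forces $\omega_i=O(1/N)$. Finally, (7.2) with $i=2$ and $B=\dot J_t$ gives $\mathbb EY=O(1)$. ∎

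We now prove Lemma 4, taking $c'\le c$. On $\mathcal O$, differentiate the equation $a=h-(J_t-\gamma)m$. In directions $dh$ along which $d\gamma=0$, it gives $dm=\mathbf H^{-1}dh$. Thus $\nabla_hm-\mathbf H^{-1}$ is bounded and has rank at most one.

Replacing the exact zero by the final point of Algorithm 1 changes $\mathbf H^{-1}$ and $D_2$ by $O(N^{-2})$. This uses Lemma 2 and the boundedness of $\mathbf H^{-1}D_1^{-1}$. Therefore

$$2\delta=\operatorname{tr}\dot J_t\big(\varphi(\mathbf H)-D_2\big)+O(1),$$

with $D_1$ and $v$ evaluated at that final point.

Given $x_0$ and $\xi$, computing $h_t$ and running Algorithm 1 takes $O(\log N)$ products with $V$ or $V^T$. By Lemma 8 there is a Haar matrix $\tilde V$, independent of this computation, with $\operatorname{rank}(V-\tilde V)=O(\log N)$. Replacing $V$ by $\tilde V$, with $D_1$ held fixed, changes $\mathbf H$ and $\dot J_t$ by $O(\log N)$ in trace norm. It does not change $\operatorname{tr}\dot J_tD_2$.

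So on $\mathcal O$ we have $|\delta|\le|Y|+C\log N$, where $Y$ is formed with $\tilde V$. Condition 1 for $D_1$ is determined by the computation, and Lemma 7 applies conditionally on it. ∎

## 8 Useful Lemmas

**Lemma 8 (Haar matrices).**

*(a) Suppose that $n$ adaptively chosen products with $V$ or $V^T$ reveal the action of $V$ on a subspace $U$. Conditionally, $V$ is a uniform isometry from $U^\perp$ onto $(VU)^\perp$. Moreover, there is a Haar matrix $\tilde V$, independent of the revealed information, with $\operatorname{rank}(V-\tilde V)\le n$.*

*(b) On each component of the orthogonal group, a function that is $L$-Lipschitz in Hilbert–Schmidt norm deviates from its mean by more than $s$ with probability at most $2e^{-cNs^2/L^2}$.*

*Proof.* The first statement in (a) is [RSF19, Lemmas 4 and 5]. For the second, let $O$ map an independent uniform orthonormal frame to an orthonormal basis of $U$, using at most $n$ reflections. Then $\tilde V=VO$ is conditionally Haar. Part (b) is in [Mec19, Chapter 5]. ∎

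Changing the sign of one row of $V$ does not change $V^T\Lambda V$. Functions of such matrices therefore have the same law on both components.

**Lemma 9 (Smallest eigenvalue of a rotated sum).** *Fix $\eta>0$, and let $v$ range over a compact subset of $(0,\infty)$. There is a $c>0$ such that the following holds for large $n$. Let $A_1,A_2\succeq\eta I$ be deterministic $n\times n$ matrices with $n^{-1}\operatorname{tr}A_i^{-1}\le v$, and let $O$ be Haar orthogonal. Then*

$$\mathbb P\big(A_1+O^TA_2O\succeq(1/v-\eta)I\big)\ge1-e^{-cn}.$$

*Proof.* Truncate the eigenvalues at a large constant. This decreases the matrices and increases the inverse traces only slightly. By Lemma 8(b), it then suffices to show that the median of the smallest eigenvalue is at least $1/v-\eta/2$. We may pass to a subsequence along which $v$ and both spectral laws converge.

Let $G_1,G_2$ be independent GOE matrices. By approximating quantile functions from below, choose continuous nondecreasing functions $\phi_i\ge\eta$ with two properties. First, with probability tending to one, the ordered eigenvalues of $\phi_i(G_i)$ are at most those of $A_i$. Second, the semicircle integral of $1/\phi_i$ is at most $v'$, where $v'$ is slightly larger than $v$.

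Since GOE eigenvectors are Haar, it suffices to bound $\phi_1(G_1)+\phi_2(G_2)$ from below. Schultz's theorem [Sch05] states that the norm of each polynomial in independent GOE matrices converges almost surely to its norm in free semicircular elements $\mathsf s_1,\mathsf s_2$. By polynomial approximation, we need only bound $d_1^{-1}+d_2^{-1}$, where $d_i=1/\phi_i(\mathsf s_i)$.

This is an instance of the variational bounds of [Leh99], and it has a short proof. In the free product Hilbert space, let $\mathcal G_1$ be spanned by the vacuum and the reduced words that begin with a function of $\mathsf s_2$. Let $\mathcal G_2=\mathcal G_1^\perp$. The centered part of $d_i$ maps $\mathcal G_i$ into its orthogonal complement. Thus, for $u=u_1+u_2$ with $u_i\in\mathcal G_i$,

$$u\cdot d_i^{-1}u\ge\frac{2\,u\cdot u_i}{v'}-\frac{u_i\cdot d_iu_i}{v'^2}\ge\frac{\|u_i\|^2}{v'}.$$

Summing over $i$ gives $d_1^{-1}+d_2^{-1}\succeq1/v'$. ∎
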